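\documentclass[12pt]{report}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}{Proposition}[chapter]
\newtheorem{corollary}{Corollary}[chapter]
\newtheorem{lemma}{Lemma}[chapter]
\newtheorem{definition}{Definition}[chapter]
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Unitarizing Measures for the Virasoro Algebra\\ and Schramm--L\"owner Evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Introduction}

This paper concerns the relation between random conformal maps and conformal field theory. For the Schramm--L\"owner evolution (SLE) the relation has two sides. One is a highest weight representation of the Virasoro algebra. The other is a coupling with a Gaussian free field (GFF) that transforms as a pre-pre-Schwarzian. Tochin \cite{Toc15} develops both for general slit L\"owner diffusions, and asks how they fit together and what else can be coupled under weaker assumptions. We drop the L\"owner equation altogether and ask which laws on univalent functions carry a unitary highest weight representation. This is the problem of \emph{unitarizing measures} posed by Airault and Malliavin \cite{AM01}.

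The main result is a complete solution (Theorem \ref{main}). A unitarizing measure with central charge $c$ and highest weight $h$ exists if and only if
\[
c=13+\frac{3\kappa}{2}+\frac{24}{\kappa}\quad\text{for some }\kappa\in(0,4],
\qquad\text{and}\qquad 2h\ge 1+\frac\kappa8 .
\]
The measure is then unique, and it comes from the SLE$_\kappa$ loop. So the algebra alone selects SLE among all random conformal maps, and the smallest admissible $2h$ is the dimension of the curve. We also solve the problem for the vacuum module. As consequences, we show that no tempered conformal restriction measure on loops has central charge above $1$, and we express Virasoro conformal blocks as moments of a Riemann map.

There are six chapters. Chapter \ref{ch1} states the problem and the theorem. Chapter \ref{ch2} derives a free field identity from the representation, and Chapter \ref{ch3} proves sufficiency. The two necessary conditions, which are the main contribution, are proved in Chapters \ref{ch4} and \ref{ch5}. The vacuum module and the consequences are collected in Chapter \ref{ch6}.

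\chapter{Virasoro algebra and univalent functions}\label{ch1}

Kirillov and Yuriev \cite{KY88,Kir98} realized highest weight modules on polynomials in the coefficients of a univalent function. Airault and Malliavin \cite{AM01} asked whether the invariant inner product is an $L^2$ product, as it is for the holomorphic discrete series of $SU(1,1)$; see also \cite{AMT02}.

A related line of work concerns conformal restriction measures on loops \cite{Wer08,KS07}. Zhan \cite{Zha21} constructed them for every central charge $c_{\rm m}\le1$. Chavez and Pickrell \cite{CP14} used Schiffer variations to compute coefficient moments when $c_{\rm m}=0$. Representations of central charge $c_{\rm m}$ were obtained from the loop measures in \cite{GQW24,BJ24}, and \cite{BJ24} proves that these measures are unique. Baverez and Jego \cite{BJ25} then found a Cameron--Martin formula with central charge $26-c_{\rm m}$ for the welding homeomorphism; see also \cite{FS25}.

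The sufficiency half of our theorem is close to an infinitesimal form of that formula, and we do not claim it as new. We include a short direct proof. To our knowledge, neither of the two sharp necessary conditions was known.

\section{Preliminaries}

Let $\cS$ be the compact class of univalent functions $f(z)=z+a_2z^2+\dots$ in the unit disk $\D$, and let $\T=\partial\D$. With $r=|z|$, the Koebe estimates \cite{Dur83} give
\begin{equation}\label{koebe}
|f(z)|\ge\frac r{(1+r)^2},\qquad
\Big|\frac{zf'(z)}{f(z)}\Big|\le\frac{1+r}{1-r},\qquad
(1-r^2)\Big|\frac{f''(z)}{f'(z)}\Big|\le6 .
\end{equation}

Grade $\cP=\C[a_2,a_3,\dots]=\bigoplus_N\cP_N$ by $\deg a_{n+1}=n$. Put
\[
\sa=a_3-a_2^2,\qquad k_{-2}=4a_3-a_2^2,\qquad k_{-1}=2a_2,\qquad k_0=1,\qquad k_n=0\quad(n>0).
\]
Define derivations of $\cP$ by their action on the series $f$:
\begin{gather*}
D_nf=z^{n+1}f'-k_nf\quad(n\ge0),\\
D_{-1}f=f'-1-k_{-1}f,\qquad D_{-2}f=\frac{f'}z-\frac1f-3a_2-k_{-2}f .
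\end{gather*}
For real $c,h$, the operators
\[
L_n=D_n+hk_n\quad(n\ge-1),\qquad L_{-2}=D_{-2}+hk_{-2}+\frac c2\,\sa
\]
generate a representation $[L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\delta_{m+n,0}$ in which $1$ has highest weight $h$ \cite{KY88,Kir98}.

For a partition $I=(i_1\ge\dots\ge i_k)$, write $v_I=L_{-i_1}\cdots L_{-i_k}1$ and $L_I=L_{i_k}\cdots L_{i_1}$. The numbers $L_Iv_J$ with $|I|=|J|=N$ form the Gram matrix of level $N$. Call $(c,h)$ \emph{regular} if all these matrices are positive definite. By the Kac determinant formula and the Friedan--Qiu--Shenker theorem \cite{KR87},
\[
c>1,\ h>0\quad\Longrightarrow\quad (c,h)\text{ is regular}\quad\Longrightarrow\quad c\ge1,\ h>0 .
\]
In the regular case the $v_I$ are a basis of $\cP$. There is then a unique inner product $\ip\cdot\cdot_{c,h}$ with $L_n^*=L_{-n}$ and $\|1\|=1$.

We also need some facts on multiplicative chaos \cite{RV14}. Let $Y$ be the centered Gaussian field on $\T$ with covariance $-\log|\zeta-\zeta'|$. Its harmonic extension $Y_r(\zeta)$, evaluated at $r\zeta$, has covariance $-\log|1-r^2\zeta\bar\zeta'|$. For $0<b<1$, the measures
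\[
\nu_r=\exp\big(\sqrt2\,bY_r-b^2\E Y_r^2\big)\frac{d\theta}{2\pi}
\]
converge weakly in probability to a measure $\nu$ without atoms.

Kahane's inequality says that raising the covariance raises the expectation of a convex function of the total mass. In particular, the moments of $\nu_r$ of order $t>1$ or $t<0$ are bounded by those of $\nu$. Together with scaling, it gives for arcs $I$
\begin{equation}\label{moments}
\E\,\nu(I)^t\le C_t|I|^{(1+b^2)t-b^2t^2}\,\E\,\nu(\T)^t,\qquad 0<t<b^{-2},
\end{equation}
with $C_t$ independent of $b$. The Fyodorov--Bouchaud formula, proved by Remy \cite{Rem20}, reads
\begin{equation}\label{FB}
\E\,\nu(\T)^t=\Gamma(1-tb^2)\,\Gamma(1-b^2)^{-t},\qquad t<b^{-2}.
\end{equation}

\section{Definition and basic properties}

\begin{definition}
A Borel probability measure $\mu$ on $\cS$ is \emph{unitarizing} for $(c,h)$ if, in $L^2(\mu)$,
\begin{equation}\label{adj}
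\ip{L_nP}{\tilde P}=\ip P{L_{-n}\tilde P},\qquad P,\tilde P\in\cP,\quad n\in\mathbb Z .
\end{equation}
\end{definition}

It is enough to check $n=1,2$. The other cases follow by conjugation and commutators.

Every $c\ge25$ can be written uniquely as
\begin{equation}\label{param}
c=1+6Q^2,\qquad Q=b+b^{-1},\qquad b=\sqrt\kappa/2,\qquad 0<\kappa\le4 .
\end{equation}
For such $c$ we put
\[
h_*=\frac12+\frac\kappa{16}=\frac{c+11-\sqrt{(c-1)(c-25)}}{48}.
\]

\begin{theorem}\label{main}
A unitarizing measure for $(c,h)$ exists if and only if $c\ge25$ and $h\ge h_*$. It is unique. For $h>h_*$ it is the law of the normalized Riemann map $f$ of the SLE$_\kappa$ loop separating $0$ from $\infty$, weighted by $\operatorname{cap}(f(\T))^{2-2h}$, where $\operatorname{cap}$ is logarithmic capacity. For $h=h_*$ it is the weak limit of these laws.
\end{theorem}

We start with uniqueness.

\begin{proposition}\label{unique}
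Let $\mu$ be unitarizing. Then $(c,h)$ is regular and the $L^2(\mu)$ product on $\cP$ is $\ip\cdot\cdot_{c,h}$. Hence $\mu$ is unique, and it is invariant under the rotations $f\mapsto e^{-i\theta}f(e^{i\theta}\cdot)$.
\end{proposition}

\begin{proof}
Since $L_0$ is symmetric, the spaces $\cP_N$ are orthogonal. If $a_{n+1}$ is the last variable present in $P$, then $L_nP=\partial P/\partial a_{n+1}\ne0$. Iterating and reordering, we find that each nonzero $P\in\cP_N$ has $L_IP\ne0$ for some $|I|=N$. But $L_IP=\ip P{v_I}$. So the form is definite on $\cP_N$ and the $v_I$ span $\cP_N$. By counting, they are a basis, and their Gram matrix is $(L_Iv_J)$. The last assertions follow from the Stone--Weierstrass theorem.
\end{proof}

\chapter{The free field from the algebraic point of view}\label{ch2}

In this chapter, we turn \eqref{adj} into an identity for Gaussian generating functionals. The algebra is the classical Coulomb gas construction \cite{DF84}. The functionals are chiral halves of those in the reverse SLE/GFF coupling \cite{She16,Toc15}. Throughout, $c=1+6Q^2$ with $Q\ge0$.

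\section{Generating functionals}

Write $[z,w]=(f(z)-f(w))/(z-w)$, so that $[z,z]=f'(z)$. We use the branch of its logarithm on $\D^2$ that vanishes at the origin. For a finite collection of complex charges $\rho=\sum_i\alpha_i\delta_{z_i}$ in $\D$, define
\[
\Phi_\rho(f)=\exp\Big(Q\sum_i\alpha_i\log f'(z_i)-\sum_{i,j}\alpha_i\alpha_j\log[z_i,z_j]\Big).
\]
Put $p_k=\sum_i\alpha_iz_i^k$ and fix the total charge $p_0=\lambda$. Then $\Phi_\rho$ is a series $\Phi^\lambda(p)$ in $p_1,p_2,\dots$. If $p_k$ has weight $k$, the coefficients of weight $N$ lie in $\cP_N$. The expansion by weight converges uniformly on $\cS$, because the points $z_i$ can be dilated slightly within $\D$.

With $\partial_k=\partial/\partial p_k$, set
\begin{align*}
A_1&=\sum_{k\ge1}kp_{k+1}\partial_k+2(Q-p_0)p_1,&
A_{-1}&=\sum_{k\ge1}kp_{k-1}\partial_k,\\
A_2&=\sum_{k\ge1}kp_{k+2}\partial_k+(3Q-2p_0)p_2-p_1^2,&
A_{-2}&=\sum_{k\ge2}kp_{k-2}\partial_k+Q\partial_2-\tfrac14\partial_1^2 .
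\end{align*}
We call $\lambda\in\C$ a \emph{root} if $\lambda(Q-\lambda)=h$.

\begin{lemma}\label{inter}
If $\lambda$ is a root, then $L_n\Phi^\lambda=A_n\Phi^\lambda$ for $n=\pm1,\pm2$.
\end{lemma}

\begin{proof}
It suffices to consider collections with all $z_i\ne0$, since these realize all values of $(p_1,\dots,p_N)$. A variation $\delta f=vf'-\pi(f)$ changes $\log[z,w]$ by
\[
\big(v(z)\partial_z+v(w)\partial_w\big)\log[z,w]+\frac{v(z)-v(w)}{z-w}-\frac{\pi(f(z))-\pi(f(w))}{f(z)-f(w)} .
\]
For $v=z^{n+1}$, the first term acts on $U=\log\Phi^\lambda$ as $\sum_{k\ge1}kp_{k+n}\partial_k$. The part $k_nf$ of $\pi(f)$ contributes $-k_n(Q\lambda-\lambda^2)$, which cancels the term $hk_n$ of $L_n$. This settles $n=-1,1,2$.

For $n=-2$, put
\[
x=\sum_i\frac{\alpha_i}{z_i},\qquad y=\sum_i\frac{\alpha_i}{f(z_i)},\qquad
y_2=\sum_i\alpha_i\big(f(z_i)^{-2}-z_i^{-2}\big).
\]
Then
\[
\frac{L_{-2}\Phi^\lambda}{\Phi^\lambda}-\sum_{k\ge2}kp_{k-2}\partial_kU
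=x\,\partial_1U+Qy_2+x^2-y^2+\frac c2\,\sa .
\]
Expanding $\log[z,w]$ to second order in $w$ gives
\[
\partial_1U=2Qa_2+2(y-x),\qquad
\partial_2U=Q(3a_3-2a_2^2)+y_2+2a_2y,\qquad \partial_1^2U=-2\sa .
\]
Thus the right-hand side above and $Q\partial_2U-\frac14(\partial_1U)^2-\frac14\partial_1^2U$ are both equal to
\[
2Qa_2x-(y-x)^2+Qy_2+\big(3Q^2+\tfrac12\big)\sa .\qedhere
\]
\end{proof}

For a second collection $\tilde\rho=\sum_j\tilde\alpha_j\delta_{w_j}$ of total charge $\tilde\lambda$, let $q_k$, $k\ge0$, be the complex conjugates of its power sums. A formal series in $(p,q)$ is \emph{balanced} if each of its terms has the same weight in $p$ as in $q$.

\begin{lemma}\label{ward}
Let $(c,h)$ be regular and let $\lambda,\tilde\lambda$ be roots. Then $\ip{\Phi^\lambda}{\Phi^{\tilde\lambda}}_{c,h}$ is the only balanced series $\cK$ with constant term $1$ such that
\begin{equation}\label{wardeq}
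A_n^{(p)}\cK=A_{-n}^{(q)}\cK,\qquad n=1,2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{inter}, the span of the coefficients of $\Phi^\lambda$ is invariant under $L_{-1}$ and $L_{-2}$. It contains $1$, so it is all of $\cP$. By counting in each degree, the coefficients form a basis. Thus every balanced series is $B(\Phi^\lambda,\Phi^{\tilde\lambda})$ for a unique sesquilinear form $B$ that makes the $\cP_N$ orthogonal. Equations \eqref{wardeq} say that $B$ satisfies \eqref{adj} for $n=1,2$. Such a form is determined by $B(1,1)$.
\end{proof}

\begin{proposition}\label{free}
Let $\mu$ be unitarizing, and let the roots $\lambda,\tilde\lambda$ satisfy $p_0+q_0=Q$. Then
\begin{equation}\label{freeeq}
\int\Phi_\rho\overline{\Phi_{\tilde\rho}}\,d\mu
=\cK_0:=\exp\Big(2\sum_{k\ge1}\frac{p_kq_k}k\Big)
=\prod_{i,j}(1-z_i\bar w_j)^{-2\alpha_i\overline{\tilde\alpha_j}} .
\end{equation}
This identity determines $\mu$ among finite measures on $\cS$.
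\end{proposition}

\begin{proof}
We have $k\partial_{p_k}\cK_0=2q_k\cK_0$ and $k\partial_{q_k}\cK_0=2p_k\cK_0$. Substitution shows that $\cK_0$ solves \eqref{wardeq} when $p_0+q_0=Q$. Now apply Lemma \ref{ward}. The last assertion holds because the coefficients of $\Phi^\lambda$ and of $\Phi^{\tilde\lambda}$ span $\cP$.
\end{proof}

\section{Change of the base point}

For $-1<t<1$, let
\[
T(z)=\frac{z+t}{1+tz},\qquad f_t=\frac{f\circ T-f(t)}{(f\circ T)'(0)}\in\cS .
\]
We have
\[
\frac{Tz-Tw}{z-w}=T'(z)^{1/2}T'(w)^{1/2},\qquad
\frac{1-Tz\,\overline{Tw}}{1-z\bar w}=T'(z)^{1/2}\,\overline{T'(w)}^{1/2}.
\]
The first identity gives, for $\rho$ of any total charge $\lambda$,
\begin{equation}\label{cov}
(f\circ T)'(0)^{\lambda(Q-\lambda)}\,\Phi_\rho(f_t)=\Phi_{T\rho}(f)\prod_iT'(z_i)^{(Q-\lambda)\alpha_i}.
\end{equation}

\begin{corollary}\label{transport}
Let $f$ have a unitarizing law, and put $u(w)=(1-|w|^2)|f'(w)|$. For every $w\in\D$ and every measurable $\psi\ge0$,
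\[
\E\,\psi\big(u(w),|f(w)|\big)=\E\Big[u(w)^{2h}\,\psi\Big(\frac1{u(w)},\frac{|f(w)|}{u(w)}\Big)\Big].
\]
\end{corollary}

\begin{proof}
By \eqref{cov}, the image of $u(t)^{2h}\mu$ under $f\mapsto f_t$ satisfies \eqref{freeeq}, because the powers of $T'$ cancel. So this image is $\mu$. At the point $-t$, the quantities $u$ and $|f|$ computed for $f_t$ equal $1/u(t)$ and $|f(t)|/u(t)$. Rotation invariance completes the proof.
\end{proof}

\begin{corollary}\label{blowup}
If a unitarizing measure exists for $(c,h)$, then there is a random $F\in\cS$ such that, for all $\rho,\tilde\rho$ of total charge zero,
\begin{equation}\label{local}
\E\big[\Phi_\rho(F)\overline{\Phi_{\tilde\rho}(F)}\big]=\exp\Big(2\sum_{k\ge1}\frac{p_kq_k+Qp_k+Qq_k}k\Big).
\end{equation}
\end{corollary}

\begin{proof}
Let $F$ be a subsequential limit in law of $f_t$ as $t\to-1$. Choose roots as in Proposition \ref{free}, and apply \eqref{freeeq} to $T\rho+\lambda\delta_0$ and $T\tilde\rho+\tilde\lambda\delta_0$. The right-hand side does not depend on $t$, since $\rho$ and $\tilde\rho$ have total charge zero. With $m(z)=\log(f(z)/z)$, formula \eqref{cov} gives
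\[
\Phi_{T\rho+\lambda\delta_0}(f)=\Phi_\rho(f_t)\prod_i(1+tz_i)^{2Q\alpha_i}\,
\exp\Big(-2\lambda\sum_i\alpha_i\big(m(Tz_i)-m(t)\big)\Big).
\]
The last factor is bounded, because $(1-|z|^2)|m'(z)|$ is bounded by \eqref{koebe}. A univalent function has a finite nonzero nontangential limit at almost every boundary point. By rotation invariance, this holds almost surely at $-1$. So the last factor tends to $1$ almost surely, and we may pass to the limit.
\end{proof}

\chapter{Loop measures and the sufficient condition}\label{ch3}

Here we obtain unitarizing measures from conformal restriction. As in \cite{CP14,BJ24,GQW24}, the tool is integration by parts along Schiffer variations.

\section{Conformal restriction}

Let $\Lambda^*(A,B)$ be the normalized Brownian loop measure of the loops that meet both $A$ and $B$ \cite{FL13}. For a conformal map $\phi\colon D\to D'$ between Jordan domains and a Jordan curve $\gamma\subset D$, put
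\[
\sigma_\phi(\gamma)=\Lambda^*(\gamma,D^c)-\Lambda^*(\phi(\gamma),D'^c).
\]
A nonzero M\"obius invariant measure $\sm$ on Jordan curves in the sphere is a \emph{restriction measure} of central charge $c_{\rm m}$ if, for all such $\phi$,
\[
\sm(d\phi(\gamma))=e^{c_{\rm m}\sigma_\phi(\gamma)/2}\,\sm(d\gamma).
\]

If $\gamma$ separates $0$ from $\infty$, write the Riemann map of its interior as $F=Rf$ with $R>0$ and $f\in\cS$. Define a rotation invariant measure $\mu_1$ on $\cS$, and its weighted versions, by
\[
\mu_1(A)=\sm\{f\in A,\ 1\le R<e\},\qquad \mu_h=\operatorname{cap}(f(\T))^{2-2h}\mu_1 .
\]
We use three known results.
\begin{enumerate}
\item For $\kappa\le4$, the SLE$_\kappa$ loop measure is a restriction measure with $c_{\rm m}=13-\frac{3\kappa}2-\frac{24}\kappa$ \cite{Zha21}. Our normalization is that of \cite{BJ24}.
\item For this measure, $\int\operatorname{cap}(f(\T))^\beta d\mu_1<\infty$ whenever $\beta<1-\kappa/8$. This is part of the formula for the electrical thickness in \cite{ACSW24}.
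\item Let $\gamma$ be a Jordan curve, and let the quasiconformal maps $\phi_\epsilon$ have dilatation $\epsilon\chi+o(\epsilon)$, compactly supported in its interior. Then \cite{SW24,GQW24}
\begin{equation}\label{var}
\frac d{d\epsilon}\Big|_{0}\sigma_{\phi_\epsilon}(\gamma)=-\frac1{3\pi}\Re\int\chi\,S_{F^{-1}}\,dA,
\end{equation}
where $S$ denotes the Schwarzian derivative.
\end{enumerate}

\section{Integration by parts}

\begin{proposition}\label{suff}
Let $\sm$ be a restriction measure of central charge $c_{\rm m}\in\mathbb R$, and suppose that $\mu_h$ is finite. Then $\mu_h$, normalized, is unitarizing for $(26-c_{\rm m},h)$.
\end{proposition}

\begin{proof}
M\"obius invariance gives $\mu_h\ne0$. By scale invariance, on the curves that separate $0$ from $\infty$,
\[
\sm_h:=\operatorname{cap}(\gamma)^{2-2h}\sm=\mu_h(df)\,R^{1-2h}dR .
\]
Let $n\in\{1,2\}$ and $\phi_t(w)=w+tw^{1-n}$, with $t\in\C$ small. These maps preserve $\operatorname{cap}(\gamma)$. Take $\Psi=\psi(R)P\overline{\tilde P}$, where $\psi\in C_c^\infty(0,\infty)$, $P\in\cP_N$ and $\tilde P\in\cP_{N+n}$. For other degrees, both sides of the desired identity vanish by rotation invariance. We have
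\begin{equation}\label{inv}
\int\Psi(\phi_t(\gamma))\,J_t(\gamma)\,d\sm_h=\int\Psi\,d\sm_h,\qquad J_t=e^{c_{\rm m}\sigma_{\phi_t}/2}.
\end{equation}
If $n=1$, then $J_t=1$. If $n=2$, extend $\phi_t$ to a small disk $|w|<\varepsilon$ by $w+t\bar w/\varepsilon^2$. Since $S_{F^{-1}}(0)=-6\sa/R^2$, formula \eqref{var} gives $\partial_tJ_t=c_{\rm m}\sa/(2R^2)$ at $t=0$.

Write $F^{1-n}/(zF')=\sum_je_jz^j$. Schiffer's variational formula \cite[Chapter 10]{Dur83} says that $F$ changes by
\[
tF^{1-n}-zF'\Big(\sum_{j\ge1}\big(te_{-j}z^{-j}-\overline{te_{-j}}\,z^j\big)+i\Im(te_0)\Big)+O(t^2).
\]
The error in each coefficient is uniform for $R$ in a compact set, because the dilatation pulled back to $\D$ is $O(t)$ and has fixed compact support. Applying \eqref{var} along the path, with the Koebe bound on Schwarzians, also gives $J_t=1+O(t)$ uniformly. So we may apply $\partial_t$ at $t=0$ under the integral in \eqref{inv}.

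\medskip\noindent\emph{The case $n=1$.}
Here $R\,(e_{-1},e_0)=(1,-2a_2)$. Hence $\partial_tR=-a_2$ and
\[
R\,\partial_tf=(-D_{-1}+a_2D_0)f,\qquad R\,\partial_{\bar t}f=(D_1-\bar a_2D_0)f .
\]
The two terms with $D_0$ contribute $-a_2P\overline{\tilde P}$. Integration by parts in $R$ contributes $(1-2h)a_2P\overline{\tilde P}$. Therefore
\[
\ip P{L_1\tilde P}=\ip{(D_{-1}+2ha_2)P}{\tilde P}=\ip{L_{-1}P}{\tilde P}.
\]

\noindent\emph{The case $n=2$.}
Put $E=7a_2^2-4a_3$. Here $R^2(e_{-2},e_{-1},e_0)=(1,-3a_2,E)$. Hence $\partial_tR=E/(2R)$ and
\[
R^2\partial_tf=\big(-D_{-2}+3a_2D_{-1}-\tfrac12ED_0\big)f,\qquad
R^2\partial_{\bar t}f=\big(D_2-3\bar a_2D_1+\tfrac12\bar ED_0\big)f .
\]
The terms with $D_0$ contribute $EP\overline{\tilde P}$, and integration by parts in $R$ contributes $hEP\overline{\tilde P}$. Thus
\[
\ip P{L_2\tilde P}=\Big\langle\Big(D_{-2}-3a_2D_{-1}-(1+h)E-\frac{c_{\rm m}}2\sa\Big)P,\tilde P\Big\rangle+3\ip{a_2P}{L_1\tilde P}.
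\]
By the first case, the last term is $3\ip{L_{-1}(a_2P)}{\tilde P}$, where
\[
L_{-1}(a_2P)=a_2D_{-1}P+(3a_3-2a_2^2+2ha_2^2)P .
\]
The operator acting on $P$ is therefore $D_{-2}+hk_{-2}+(13-c_{\rm m}/2)\sa$. This is $L_{-2}$ with $c=26-c_{\rm m}$.
\end{proof}

For the SLE$_\kappa$ loop, $\mu_h$ is finite when $h>h_*$. Since $\cS$ is compact and \eqref{adj} is continuous in $h$, every limit point as $h\downarrow h_*$ is unitarizing for $(c,h_*)$. By uniqueness the limit exists. This proves the sufficiency in Theorem \ref{main} and the description of the measure.

\chapter{Coupling with the GFF and the central charge}\label{ch4}

The reverse coupling of a L\"owner diffusion forces $Q=2/\sqrt\kappa+\sqrt\kappa/2\ge2$ \cite[Chapter 5]{Toc15}. We show that the bound $Q\ge2$ holds for an arbitrary random conformal map that pulls the whole-plane field back to the Neumann field.

\section{The coupling identity}

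Let $F\in\cS$ be random, and let $X$ be an independent whole-plane GFF with covariance $-\log|z-w|$. Let $\eta$ be a fixed harmonic function in $\D$. Suppose that $X\circ F+Q\log|F'|-\eta$ is a Neumann GFF modulo constants. Taking Laplace transforms of circle averages, as in \eqref{cond} below, gives
\begin{equation}\label{coupling}
\E|\Phi_\rho(F)|^2=e^{2\sum_i\alpha_i\eta(z_i)}\prod_{i,j}|1-z_i\bar z_j|^{-2\alpha_i\alpha_j}
\end{equation}
for all real charges with $\sum_i\alpha_i=0$. Identity \eqref{local} implies \eqref{coupling} with $\eta=-2Q\log|1-z|$. So the necessity of $c\ge25$ follows from Proposition \ref{unique}, Corollary \ref{blowup} and the next theorem.

\section{The bound on $Q$}

\begin{theorem}\label{Qbound}
Let $Q\ge0$. Suppose that a random $F\in\cS$ satisfies \eqref{coupling}, where $\eta$ is harmonic and bounded near some arc $J\subset\T$. Then $Q\ge2$.
\end{theorem}

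For $Q<2$ we construct a subcritical chaos whose mass can lie neither where $F$ is bounded nor where $F$ is large.

\begin{proof}
Write
\[
N_\alpha(z)=|\Phi_{\alpha(\delta_z-\delta_0)}(F)|^2=|F'(z)|^{2\alpha(Q-\alpha)}\,|F(z)/z|^{4\alpha^2}.
\]
By \eqref{coupling},
\begin{equation}\label{Nalpha}
\E N_\alpha(z)=e^{2\alpha(\eta(z)-\eta(0))}(1-|z|^2)^{-2\alpha^2}.
\end{equation}
Suppose first that $Q=0$. The first order in $\alpha$ shows that $\eta$ is constant. The second order gives $\E\log|z^2F'/F^2|=\log(1-|z|^2)$. This is impossible, as the left-hand side is harmonic.

Now suppose that $0<Q<2$. Put $\alpha_0=Q/4$ and fix $\alpha$ with $\alpha_0<\alpha<\min(1/2,Q/2)$.

\medskip\noindent\emph{Step 1: the chaos.}
Let $\omega_z$ be the uniform probability measure on the circle of radius $(1-|z|)/2$ about $z$. For $|z|\ge3/4$, put
\[
H(z)=(X\circ F,\ \omega_z-\omega_0)+Q\log|F'(z)|-\eta(z)+\eta(0).
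\]
For real $\alpha_i$, let $\rho=\sum_i\alpha_i(\delta_{z_i}-\delta_0)$ and $\omega=\sum_i\alpha_i(\omega_{z_i}-\omega_0)$. Since $\log|[z,w]|$ is harmonic in each variable,
\begin{equation}\label{cond}
\E\big[e^{2\sum_i\alpha_iH(z_i)}\,\big|\,F\big]
=|\Phi_\rho(F)|^2\exp\Big(-2\int\eta\,d\rho-2\iint\log|z-w|\,d\omega\,d\omega\Big).
\end{equation}
Take expectations and use \eqref{coupling}. We find that $H$ is a centered Gaussian process with covariance
\[
-\log|1-z\bar z'|-\iint\log|w-w'|\,d(\omega_z-\omega_0)(w)\,d(\omega_{z'}-\omega_0)(w').
\]
On the circle $|z|=|z'|=r$, this is at most $-2\log|1-z\bar z'|+C$. Define
\[
\xi_r(d\theta)=\frac{e^{2\alpha H(re^{i\theta})}}{\E\, e^{2\alpha H(re^{i\theta})}}\,\frac{d\theta}{2\pi}.
\]
By Kahane's inequality, we may compare $\xi_r$ with $\nu$ for $b=2\alpha<1$. Fix $1<t<\min(2,b^{-2})$. The exponent of $|I|$ in \eqref{moments} then exceeds $1$. Summing over all dyadic arcs gives
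\begin{equation}\label{dyadic}
\sup_r\ \E\sum_I\xi_r(I)^t<\infty .
\end{equation}

\noindent\emph{Step 2: little mass lies where $F$ is large.}
Put $\ell(x)=\log\log(e+x)$ and $g=|F'|\,\ell'(|F|)$. By univalence,
\[
\int_\D g^2\,dA\le\int_\C\ell'(|w|)^2\,dA<\infty .
\]
For a dyadic arc $I$ of normalized length $|I|$, let
\[
B_I=\{s\zeta:\ \zeta\in I,\ 1-|I|\le s\le1-|I|/2\},\qquad o_I=|I|\sup_{B_I}g .
\]
By \eqref{koebe}, $g$ varies by a bounded factor on $B_I$. Hence $\sum_Io_I^2\le C$ with an absolute constant. Integration along a radius gives $\ell(|F(r\zeta)|)\le\sum_{I\ni\zeta}o_I$. Therefore
\[
\int\ell(|F(re^{i\theta})|)\,d\xi_r\le\sum_Io_I\xi_r(I)\le C\Big(\sum_I\xi_r(I)^t\Big)^{1/t}.
\]
By \eqref{dyadic}, we obtain, uniformly in $r$,
\begin{equation}\label{large}
\E\,\xi_r\{\theta:|F(re^{i\theta})|>M\}\le C/\ell(M).
\end{equation}

\noindent\emph{Step 3: no mass remains where $F$ is bounded.}
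By \eqref{cond}, the conditional mean of the density of $\xi_r$, given $F$, is $N_\alpha/\E N_\alpha$. Put $y=1-r$. If $|z|=r$ and $|F(z)|\le M$, then \eqref{koebe} gives $|F'(z)|\le CM/y$. Since $\alpha_0<\alpha<Q/2$, it follows that
\[
N_\alpha(z)\le C_M\,N_{\alpha_0}(z)\,y^{-2\alpha(Q-\alpha)+2\alpha_0(Q-\alpha_0)} .
\]
Now use \eqref{Nalpha} for both $\alpha$ and $\alpha_0$. As $Q=4\alpha_0$, we get
\[
\E\,\xi_r\big(J\cap\{|F|\le M\}\big)\le C_M\,y^{4(\alpha-\alpha_0)^2}\longrightarrow0 .
\]
Together with \eqref{large}, this gives $|J|=\E\,\xi_r(J)\le C/\ell(M)$ for every $M$, a contradiction.
\end{proof}

\chapter{The highest weight and the dimension}\label{ch5}

It remains to show that $2h\ge1+\kappa/8$. We follow the pattern of Sullivan's argument that the exponent of a conformal density is at least the critical exponent \cite{Sul79}. For $c=26$, the bound agrees with the one found by Wu for radial restriction measures \cite{Wu15}. We use the parameters \eqref{param}.

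\section{A technical proposition}

The following estimate is purely algebraic and does not assume that a unitarizing measure exists. Its proof uses a Dotsenko--Fateev integral \cite{DF84} with a negative number of screening charges, understood as a moment of $\nu$. The same weighting by boundary length occurs in the welding results of \cite{ACSW24}.

\begin{proposition}\label{lower}
Let $c\ge25$, $Q/2<\lambda<Q$, $h=\lambda(Q-\lambda)$ and $0<\alpha<Q/4$. Write
\[
f'(z)^{\alpha(Q-\alpha)}\big(f(z)/z\big)^{-2\alpha(\lambda-\alpha)}=\sum_N\varphi_Nz^N .
\]
There is $C>0$ such that
\[
\sum_N\|\varphi_N\|_{c,h}^2\,r^{2N}\ge C^{-1}(1-r^2)^{-2\alpha^2},\qquad 0\le r<1 .
\]
\end{proposition}

\begin{proof}
Assume first that $b<1$. Put $s=(Q-2\lambda)/b<0$ and
\[
V(\zeta)=2b\sum_{k\ge1}\frac{p_k\zeta^{-k}+q_k\zeta^k}k,\qquad
m_k=\int\zeta^ke^V\,d\nu,\qquad Z=\E\,m_0^s .
\]
We claim that, as formal series with $p_0=q_0=\lambda$,
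\begin{equation}\label{screen}
\ip{\Phi^\lambda}{\Phi^\lambda}_{c,h}=\cK_0\,Z\big/\E\,\nu(\T)^s .
\end{equation}

\medskip\noindent\emph{Step 1: two loop equations.}
Let
\[
M_k=s\,\E[m_0^{s-1}m_k],\qquad M_{11}=s(s-1)\,\E[m_0^{s-2}m_1^2],\qquad
\Sigma_n=2b\sum_{k\ge1}(q_kM_{n+k}-p_kM_{n-k}).
\]
It is enough to treat real trigonometric polynomials $V$. Replace $\nu$ by $\nu_r$ for the moment. Multiply the identity
\[
\int\partial_\theta\big(\zeta^ne^{V+\sqrt2\,bY_r}\big)\,d\theta=0
\]
by $s\,m_0^{s-1}$ and take expectations. Integrate the Gaussian variable $\partial_\theta Y_r$ by parts, noting that it is uncorrelated with $Y_r$ at the same point. After symmetrization, the kernel of the resulting double integral is uniformly bounded and converges locally uniformly off the diagonal. Since $\nu$ has no atoms and the negative moments are bounded, we may let $r\to1$. This gives
\[
nM_n+\Sigma_n=\frac{b^2}2s(s-1)\,\E\Big[m_0^{s-2}\iint(\zeta^n-\zeta'^n)\frac{\zeta+\zeta'}{\zeta-\zeta'}\,e^{V(\zeta)+V(\zeta')}\,d\nu\,d\nu\Big].
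\]
Since $1-b^2(s-1)=2b\lambda$, the cases $n=1,2$ read
\begin{equation}\label{loop}
2b\lambda M_1+\Sigma_1=0,\qquad (2b\lambda+1)M_2-b^2M_{11}+\Sigma_2=0 .
\end{equation}

\noindent\emph{Step 2: proof of \eqref{screen}.}
We have
\[
k\partial_{p_k}Z=2bM_{-k},\qquad k\partial_{q_k}Z=2bM_k,\qquad
\partial_{q_1}^2Z=4b^2(M_2+M_{11}),\qquad M_0=sZ .
\]
Substituting, and using $sb=Q-2\lambda$ and $bQ=1+b^2$, we find
\begin{align*}
\cK_0^{-1}\big(A_{-1}^{(q)}-A_1^{(p)}\big)(\cK_0Z)&=2b\lambda M_1+\Sigma_1,\\
\cK_0^{-1}\big(A_{-2}^{(q)}-A_2^{(p)}\big)(\cK_0Z)&=(2b\lambda+1)M_2-b^2M_{11}+\Sigma_2 .
\end{align*}
Both vanish by \eqref{loop}. The series $Z$ is balanced, because the law of $\nu$ is rotation invariant. Lemma \ref{ward} now gives \eqref{screen}.

\medskip\noindent\emph{Step 3: the estimate.}
Take $\rho=\tilde\rho=\alpha\delta_r+(\lambda-\alpha)\delta_0$, so that $p_k=q_k=\alpha r^k$ for $k\ge1$. Then
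\begin{equation}\label{norm}
\sum_N\|\varphi_N\|^2r^{2N}=(1-r^2)^{-2\alpha^2}\,\frac{\E\,m_0^s}{\E\,\nu(\T)^s},\qquad
m_0=\int|1-r\zeta|^{-4b\alpha}\,d\nu ,
\end{equation}
as Taylor series at $0$. The right-hand side is real analytic on $(-1,1)$ and the coefficients are nonnegative. By Pringsheim's theorem, \eqref{norm} holds for all $0\le r<1$.

Since $\alpha<Q/4$, we can choose $\epsilon\in(0,1)$ with $4b\alpha<1+b^2(1-\epsilon)$. Use $|1-r\zeta|\ge|1-\zeta|/2$ and split $\T$ dyadically according to the distance from $1$. Subadditivity of $x^\epsilon$ and \eqref{moments} give $\E\,m_0^\epsilon\le C\,\E\,\nu(\T)^\epsilon$. By Jensen's inequality and \eqref{FB},
\[
\frac{\E\,m_0^s}{\E\,\nu(\T)^s}\ge\frac{(\E\,m_0^\epsilon)^{s/\epsilon}}{\E\,\nu(\T)^s}
\ge\frac{\big(C\,\Gamma(1-\epsilon b^2)\big)^{s/\epsilon}}{\Gamma(1-sb^2)} .
\]
This proves the proposition for $b<1$.

For $b=1$, let $b\uparrow1$ with $\lambda$, $\alpha$ and $\epsilon$ fixed. The lower bound is uniform. Each $\|\varphi_N\|^2$ converges, since the limiting pair $(c,h)$ is regular. The ratio in \eqref{norm} is at most $2^{-4b\alpha s}$, so the power series are locally uniformly bounded in $\D$. They therefore converge, and the bound passes to the limit.
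\end{proof}

\section{End of the proof of the main theorem}

\begin{proof}[Proof that $h\ge h_*$]
Suppose that $\mu$ is unitarizing, with $c\ge25$ and $0<h<h_*$. Note that $h_*=\frac b2(Q-\frac b2)$, so the larger root satisfies $Q-b/2<\lambda<Q$. Put
\[
\beta_1=2\alpha(Q-\alpha),\qquad \beta_2=4\alpha(\lambda-\alpha).
\]
At $\alpha=b/2$ we have $2h<\beta_1<2<\beta_2$. Fix $\alpha$ slightly smaller than $b/2$, so that these inequalities persist. Then $\alpha<Q/4$. Consider
\[
\mathcal I=\E\int_{|w|>1/2}u(w)^{\beta_1}|f(w)|^{-\beta_2}\,\frac{dA(w)}{(1-|w|^2)^2}.
\]
By Propositions \ref{unique} and \ref{lower}, and rotation invariance,
\[
\mathcal I\ge C^{-1}\int_{1/2}^1(1-r)^{\beta_1-2\alpha^2-2}\,dr=\infty,
\]
because $\beta_1-2\alpha^2-1=-(b-2\alpha)(b^{-1}-2\alpha)<0$.

On the other hand, \eqref{koebe} gives $|f|\ge2/9$ and $u\le C|f|$ for $|w|>1/2$. Put $\epsilon=\min(\beta_2-2,\ \beta_1-2h)>0$. On the event $u\ge1$,
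\[
u^{\beta_1}|f|^{-\beta_2}\le Cu^2|f|^{-2-\epsilon}.
\]
For the event $u<1$, Corollary \ref{transport} gives
\[
\E\big[u^{\beta_1}|f|^{-\beta_2};\ u<1\big]
=\E\big[u^{2h-\beta_1}(u/|f|)^{\beta_2};\ u>1\big]
\le C\,\E\big[u^2|f|^{-2-\epsilon}\big].
\]
Changing variables by the univalent map $f$, we obtain
\[
\mathcal I\le C\int_{|z|\ge2/9}|z|^{-2-\epsilon}\,dA(z)<\infty .
\]
This contradiction completes the proof of Theorem \ref{main}.
\end{proof}

\chapter{Important special cases}\label{ch6}

We first treat the vacuum module, which Theorem \ref{main} does not cover. We then give two consequences of the theorem.

\section{The vacuum module}

Let $\cP^{\rm vac}\subset\cP$ consist of the polynomials that depend on $g=1/f$ only modulo additive constants. Equivalently, these are the polynomials in the coefficients of $S_f$. For $h=0$ they form a submodule. This is the setting of the quotient of the diffeomorphism group by the M\"obius group \cite{Kir98,AMT02}.

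\begin{theorem}
Let $h=0$. There is a probability measure on $\cS$ satisfying \eqref{adj} on $\cP^{\rm vac}$ if and only if $c\ge25$.
\end{theorem}

\begin{proof}
\emph{Sufficiency.}
Let $F$ be given by Corollary \ref{blowup}, applied with $(c,1)$. Let $\cK$ be the right-hand side of \eqref{local}. With $p_0=q_0=0$, substitution gives, for $n=1,2$,
\[
\big(A_n^{(p)}-A_{-n}^{(q)}\big)\cK=2Q\sum_{k\ge1}(p_k-q_k)\,\cK=\sum_{k\ge1}k\big(p_k\partial_{p_k}-q_k\partial_{q_k}\big)\cK .
\]
Apply Lemma \ref{inter} with $\lambda=0$. For $P,\tilde P$ of degrees $N,\tilde N$ in the submodule generated by $1$, we get
\[
\ip{L_nP}{\tilde P}-\ip P{L_{-n}\tilde P}=(N-\tilde N)\ip P{\tilde P},
\]
where the product is that of the law of $F$. The right-hand side vanishes, by induction on $N+\tilde N$. Indeed, write the polynomial of larger degree as a sum of terms in the images of $L_{-1}$ and $L_{-2}$, and use the identity in lower degree.

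For $c>1$, the irreducible module with $h=0$ has character $\prod_{n\ge2}(1-x^n)^{-1}$ \cite{KR87}. This is also the character of $\cP^{\rm vac}$, so $1$ generates $\cP^{\rm vac}$.

\medskip\noindent\emph{Necessity.}
From such a measure $\mu$ we build a unitarizing measure on all of $\cP$, by an averaging in the spirit of Patterson \cite{Pat76}. For $0<|w|<1$, let
\[
f^w=\frac1{g-g(w)},\qquad W=-w^2g'(w),\qquad G_P(w)=W^hP(f^w)\quad(P\in\cP),
\]
where $h>0$ is chosen below. The function $f^w$ is univalent and normalized, with a pole at $w$. The Laurent coefficients of $G_P$ lie in $\cP^{\rm vac}$, and the series converges uniformly in $f$, locally in $w$.

For $|n|\le2$ we have $D_ng=z^{n+1}g'+\pi_n(g)$. Here $\pi_n$ is the unique polynomial with $\pi_n(0)=0$ that makes the sum regular at $z=0$, and $\pi_n'(0)=k_n$. Hence $D_n-w^{n+1}\partial_w$ acts on $g-g(w)$ as $D_n$ evaluated at $f^w$, and $k_n(f^w)=\pi_n'(g(w))$. The same operator maps $\log W$ to $(n-1)w^n+\pi_n'(g(w))$. Since $\sa(f^w)=\sa(f)$, we conclude that
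\begin{equation}\label{pole}
L_n^{(c,0)}G_P=G_{L_n^{(c,h)}P}+\big(w^{n+1}\partial_w+h(n-1)w^n\big)G_P .
\end{equation}

Put $\tau=-\log(1-|w|^2)$. Let $a(\tau)$ be $e^{(1-2h)\tau}$ times the circle average of $\E|W|^{2h}$. The distortion theorem gives $|\log|W||\le\tau$, so $\limsup\tau^{-1}\log a(\tau)$ is continuous in $h$. It equals $1$ at $h=0$, and it is at most $0$ at $h=1$ by the area theorem. Choose $h\in(0,1]$ at which it vanishes. Then choose a sequence $\tau_0\to\infty$ along which $\log a(\tau_0)=o(\tau_0)$.

Fix $\epsilon>0$ and let $k(w)=\exp\big((2-2h)\tau-\epsilon|\tau-\tau_0|\big)$. Let $\mu'$ be the image of $|W|^{2h}k\,d\mu\,dA$, restricted to $|w|>1/2$, under $(f,w)\mapsto f^w$. Its mass $|\mu'|$ is finite. It is at least $e^{-o(\tau_0)}$, because circle averages increase with the radius. A bounded range of $\tau$ contributes only $O(e^{-\epsilon\tau_0})$.

Let $n\in\{1,2\}$ and $m(w)=\ip{G_P}{G_{\tilde P}}_\mu$, so that $|m|\le C\,\E|W|^{2h}$. Put $\mathcal V=w^{n+1}\partial_w-\bar w^{1-n}\partial_{\bar w}$. By \eqref{pole} and the hypothesis on $\mu$,
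\[
\ip{L_nP}{\tilde P}_{\mu'}-\ip P{L_{-n}\tilde P}_{\mu'}
=-\int_{|w|>1/2}k\,\big(\mathcal V+h(n-1)w^n+h(n+1)\bar w^{-n}\big)m\,dA .
\]
Integrate by parts. The inner boundary term is $O(e^{-\epsilon\tau_0})$. The outer one vanishes, since the normal component of $\mathcal V$ is $O(1-|w|)$. Up to $O(1-|w|)$, we have $\operatorname{div}\mathcal V=2nw^n$ and $\mathcal V\tau=-nw^n$. The integrand thus becomes $km$ times
\[
w^n\big(2n-n(2-2h)-2hn\big)+O(\epsilon+1-|w|)=O(\epsilon+1-|w|).
\]
Let $\tau_0\to\infty$ and then $\epsilon\to0$. The coefficients of $f^w$ stay bounded and its pole tends to $\T$. So a subsequential limit of $\mu'/|\mu'|$ is a measure on $\cS$ that is unitarizing for $(c,h)$. Theorem \ref{main} gives $c\ge25$.
\end{proof}

\section{Loop measures with central charge above one}

Call a restriction measure \emph{tempered} if the mass of the curves that separate the two boundary circles of $\{1<|w|<M\}$ is finite and grows at most polynomially in $M$. For the SLE loop measures the growth is logarithmic.

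\begin{corollary}
A tempered restriction measure of central charge $c_{\rm m}$ exists if and only if $c_{\rm m}\le1$.
\end{corollary}

\begin{proof}
Existence is Zhan's theorem. Conversely, a curve with $8\le R<8e$ and $\operatorname{cap}(f(\T))\le M$ lies in $\{1<|w|<CM\}$. By scale invariance, $\mu_1\{\operatorname{cap}(f(\T))\le M\}$ therefore grows at most polynomially. So $\mu_h$ is finite for large $h$. Proposition \ref{suff} and Theorem \ref{main} give $26-c_{\rm m}\ge25$.
\end{proof}

\section{Conformal blocks}

For regular $(c,h)$ and complex $\Delta_1,\Delta_2$, let $\xi_N=\xi_N(\Delta_1,\Delta_2)\in\cP_N$ be the vectors determined by $\xi_0=1$ and
\begin{equation}\label{chain}
L_n\xi_N=(h+N-n-\Delta_1+n\Delta_2)\,\xi_{N-n},\qquad n\ge1 .
\end{equation}
The four-point conformal block of \cite{BPZ84} is the formal series
\[
\mathcal F(x)=\sum_N\big\langle\xi_N(\Delta_1,\Delta_2),\,\xi_N(\bar\Delta_4,\bar\Delta_3)\big\rangle_{c,h}\,x^N .
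\]
Its convergence in $\D$ was proved in \cite{GKRV24} for almost every $h$ in the Liouville spectrum, under Seiberg-type bounds on the external weights. A different probabilistic formula, for the torus block, is given in \cite{GRSS24}.

\begin{corollary}
Let $c\ge25$ and $h\ge h_*$, and let $f$ have the unitarizing law. For all complex $\Delta_1,\dots,\Delta_4$, the series $\mathcal F$ converges in $\D$, and for $z,w\in\D$,
\[
\mathcal F(z\bar w)=\E\Big[f'(z)^{\Delta_2}\Big(\frac{f(z)}z\Big)^{h-\Delta_1-\Delta_2}\ \overline{f'(w)}^{\,\Delta_3}\ \overline{\Big(\frac{f(w)}w\Big)}^{\,h-\Delta_4-\Delta_3}\Big].
\]
\end{corollary}

\begin{proof}
For $n\ge1$, the operator $L_n$ acts on $(f')^{\Delta_2}f^{\,h-\Delta_1-\Delta_2}$ as $z^{n+1}\partial_z+(n+1)\Delta_2z^n$. So the Taylor coefficients of $(f')^{\Delta_2}(f/z)^{h-\Delta_1-\Delta_2}$ satisfy \eqref{chain}. This Taylor series converges uniformly on $\cS$, and Proposition \ref{unique} applies term by term.
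\end{proof}

\section*{Conclusions and perspectives}

\begin{enumerate}
\item At $h=h_*$ the measure was obtained only as a limit. We expect it to describe one side of a two-sided whole-plane SLE$_\kappa$ through $\infty$. This is not proved here.
\item For $Q\ge2$, Corollary \ref{blowup} provides a random map satisfying \eqref{coupling}. It would be interesting to know whether real charges alone determine its law, as complex charges do in Proposition \ref{free}.
\item The same question can be asked for other Lie algebras with a Coulomb gas representation, such as the affine algebras.
\end{enumerate}

\end{document}
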